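# Castelnuovo and Halphen bounds for the Betti numbers of singular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article we bound the total Betti number $b(X)$ of an irreducible, nondegenerate complex projective variety $X$ of dimension $n$, codimension $a$ and degree $d$, with no hypothesis on its singularities.

We first prove a bound of Halphen type: if $X$ lies on no $(n+1)$-fold of degree less than $s$, then $b(X)\le(1+o(1))\,d^{n+1}/s^n$ as $d$ grows. We then study divisors on varieties of minimal degree and deduce that $b(X)<d^{n+1}/a^n$ for all large $d$. This extends to arbitrary varieties the Castelnuovo bound proved by Zak for nonsingular ones. Examples show that both leading constants are optimal, and that for singular varieties the second inequality can fail until $d$ is of order $a^n$.

## 1. Introduction

This article deals with the following problem: how large can the cohomology of a nondegenerate projective variety $X$ be, given its dimension $n$, its codimension $a$ and its degree $d$? For curves the answer goes back to Castelnuovo and Halphen. In higher dimension Harris [H1] found the sharp bound for the geometric genus. For nonsingular $X$, Laszlo and Viterbo [LV] bounded the total Betti number $b(X)$ by $2^{n^2+2}d^{n+1}$. Zak [Z] then obtained the Castelnuovo bound in that setting: if $X$ is nonsingular and $d$ is large, then
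$$b(X)<d^{n+1}/a^n .$$

The bounds of Castelnuovo and Harris do not require smoothness. Whether Zak's bound does has, as far as we know, remained open. His proof uses Lefschetz theory on $X$. One cannot reduce to that situation, since Betti numbers are not birational invariants and a singular variety need not be smoothable.

The estimates available for singular varieties depend on the degrees of the equations, as in the work of Milnor [Mi], Katz [Ka] and Wan and Zhang [WZ]. For arbitrary $X$, the bound of [WZ] gives $O(d^{2n+1})$. Sharp leading terms are known for hypersurfaces and complete intersections ([MPT], [WZ]). The closest result is due to Pan, Zhang and Zhang [PZZ]. They treat sections of a fixed $(n+1)$-fold of degree $s$ by hypersurfaces. In our notation their leading term is $3d^{n+1}/s^n$, and it is $d^{n+1}/s^n$ if the $(n+1)$-fold is a local complete intersection.

We show that the Castelnuovo bound, together with its refinement in the style of Halphen, holds for all irreducible varieties. The two statements are Theorem 5.2 and Theorem 4.4, which we collect here.

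**Theorem 1.** *Let $n,a\ge1$. Let $X\subset\mathbf P^{n+a}$ be an irreducible, nondegenerate variety of dimension $n$ and degree $d$, with arbitrary singularities. Let $b(X)$ be the sum of its Betti numbers with coefficients in any field.*

1) *There is a number $d_0(n,a)$ such that, if $d\ge d_0$, then*
$$b(X)<\frac{d^{n+1}}{a^n}.$$
2) *For every integer $s\ge1$ and every $\varepsilon>0$ there is a number $d_1(n,a,s,\varepsilon)$ such that, if $d\ge d_1$ and $X$ lies on no irreducible $(n+1)$-fold of degree less than $s$, then*
$$b(X)\le(1+\varepsilon)\frac{d^{n+1}}{s^n}.$$

We do not compute $d_0$ or $d_1$. Here are some consequences and complements.

(1) *Every irreducible $n$-fold of degree $d$, with $d$ large in terms of $n$ alone, satisfies $b(X)<d^{n+1}$.* Indeed, a general projection to $\mathbf P^{2n+1}$ is a homeomorphism onto its image and preserves the degree. So only the codimensions $a\le n+1$ have to be considered.

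(2) *If $d$ is large and $b(X)>(1+\varepsilon)d^{n+1}/(a+1)^n$, then $X$ is a divisor on a variety of minimal degree.* This is part 2) with $s=a+1$.

(3) If $X$ is defined over $\mathbf R$, the same bounds hold for the mod $2$ Betti numbers of $X(\mathbf R)$, by the Smith–Thom inequality.

(4) The constants $1/a^n$ and $1/s^n$ are optimal (Proposition 5.3). Moreover, for fixed $n\geq2$ the number $d_0(n,a)$ grows at least like $a^n$ (Proposition 5.4).

Let us describe the techniques. We regard $X$ as a finite cover of $\mathbf P^n$ which factors through a hypersurface $Y\subset\mathbf P^{n+1}$. The fibers of $X\to Y$ can be recovered from a bounded number of traces. Using this, we show in Section 3 that removing the preimage of a hypersurface of degree $o(d)$ changes $b(X)$ by $o(d^{n+1})$.

In Section 4 we choose that hypersurface so that what remains is either smooth with little cohomology, or a member of a base-point-free system on a smooth affine $(n+1)$-fold. In the second case we smooth it and count critical points. As in [Z], the sharp constant comes from the Hodge index inequality. Finally, in Section 5 we control the term of order $d^n$ on varieties of minimal degree.

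**Convention.** We work over $\mathbf C$. Cohomology has coefficients in a field $\mathbf F$, and no constant depends on $\mathbf F$. Unless we say otherwise, the constants implied by $O(\cdot)$ depend only on the dimension of the ambient space.

## 2. Estimates for Betti numbers

In this section we gather the auxiliary results needed later. Lemmas 2.2, 2.3 and 2.4 are known. The way we combine them in Lemma 2.5 follows [Ka] and [WZ]. For constructible and perverse sheaves we refer to [D].

**Notation 2.1.** For an algebraic set $U$ we write
$$h^i(U)=\dim H^i_c(U,\mathbf F),\qquad b(U)=\sum h^i(U),\qquad \chi(U)=\sum(-1)^ih^i(U).$$
If $T\subset U$ is closed, we use without comment the inequalities
$$h^i(U)\le h^i(T)+h^i(U\setminus T),\quad h^i(T)\le h^i(U)+h^{i+1}(U\setminus T),\quad h^i(U\setminus T)\le h^i(U)+h^{i-1}(T).$$

**Lemma 2.2.** *Let $U\subset\mathbf P^M$ be locally closed of dimension at most $m$, and let $H$ be a general hyperplane. The Gysin map $H^{i-2}_c(U\cap H)\to H^i_c(U)$ is surjective for $i>m$ and bijective for $i>m+1$.*

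*Proof.* Let $\mathcal F$ be the extension by zero of $\mathbf F_U$ to $\overline U$. The hyperplane $H$ is transversal to a Whitney stratification adapted to $\mathcal F$, so $H^i_{H\cap\overline U}(\overline U,\mathcal F)=H^{i-2}_c(U\cap H)$. By Artin vanishing, $H^i(\overline U\setminus H,\mathcal F)=0$ for $i>m$. $\square$

The next lemma is the specialization principle used in [WZ].

**Lemma 2.3.** *Let $\mathcal U$ be an affine algebraic set which is locally defined by $c\ge0$ equations in a smooth variety of dimension $m+c+1$. Let $f:\mathcal U\to\mathbf C$ be a morphism with fibers $U_t$. Then $h^i(U_t)=0$ for all $t$ and all $i<m$, and $h^m(U_0)\le h^m(U_t)$ for general $t$.*

*Proof.* The complex $\mathbf F_{\mathcal U}[m+1]$ lies in ${}^pD^{\ge0}$. Since $f$ is affine, so does $Rf_!\mathbf F[m+1]$. On a smooth curve this means that $R^if_!\mathbf F=0$ for $i<m$ and that $R^mf_!\mathbf F$ has no sections with finite support. Hence the stalk of $R^mf_!\mathbf F$ at $0$ injects into the nearby stalks. $\square$

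We apply Lemma 2.3 by joining a given system of equations to a general one by a line.

**Lemma 2.4.** *Let $U\subset\mathbf C^M$ be smooth, closed and of pure dimension $m$. Let $\varphi_0,\dots,\varphi_m$ be general affine linear functions and put $U_j=U\cap\{\varphi_{j+1}=\dots=\varphi_m=0\}$. The number $\alpha_j$ of critical points of $\varphi_j$ on $U_j$ is finite, and $b(U)\le\alpha_0+\dots+\alpha_m$.*

*Proof.* This is the Lefschetz pencil theorem for affine varieties (cf. [STV]). The critical points are nondegenerate and the axis of the pencil is transversal to the strata at infinity. Hence, up to homotopy, $U_j$ is obtained from $U_{j-1}$ by attaching $\alpha_j$ cells. Poincaré duality gives the statement for compact supports. $\square$

**Lemma 2.5.** *Let $T\subset\mathbf C^p$ be defined by $c\ge0$ polynomials of degrees at most $e_1,\dots,e_c$, where $1\le e_i\le\ell$, and assume $\dim T\le p-c$. Let $S\subset T\times\mathbf C^r$ be a difference of two closed subsets. Assume that each of them is defined by any number of polynomials of degree at most $B\ell$ in the first $p$ variables and at most $B$ in the last $r$. Then*
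$$b(S)\le C(p,r,B)\,e_1\cdots e_c\,\ell^{p-c}.$$

*Proof.* It suffices to treat closed subsets, hence also to treat $T\times\mathbf C^r$ and the complements of closed subsets. A closed subset is cut out by $p+r+1$ general linear combinations of its equations. By Mayer–Vietoris, after enlarging $B$, we may therefore assume that $S=\{f\ne0\}$ for a single polynomial $f$.

We view $S$ as the set $\{uf=1\}$ in $T\times\mathbf C^{r+1}$. It has dimension at most $m=p-c+r$. Lemma 2.3, applied to a constant family, gives $h^i(S)=0$ for $i<m$. By Lemma 2.2, $h^{m+j}(S)\le h^{m-j}(S_j)$, where $S_j$ is the section of $S$ by $j$ general hyperplanes.

By Lemma 2.3, $h^{m-j}(S_j)\le b(S')$, where $S'$ is defined by $c+1+j$ general polynomials subject to the same degree bounds. Let $T'\subset\mathbf C^p$ be defined by the first $c$ of them. The variety $S'$ is smooth, so Lemma 2.4 applies. Each $\alpha_i$ counts a finite subset of $T'\times\mathbf C^{r+1}$ defined by polynomials of bidegree $(O(\ell),O(1))$. By Bézout's theorem, $\alpha_i$ is at most the degree of $\overline{T'}\times\mathbf P^{r+1}$ in the corresponding Segre–Veronese embedding. That degree is $O(e_1\cdots e_c\ell^{p-c})$. $\square$

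**Lemma 2.6.** *Let $V$ be a smooth irreducible projective variety of dimension $k\ge1$, and let $H$ be a nef divisor with $H^k>0$. If the base locus of a linear subsystem of $|L|$ has $\mu\ge1$ isolated points, then*
$$\mu\le (L\cdot H^{k-1})^k/(H^k)^{k-1}.$$

*Proof.* This is clear for $k=1$, so let $k\geq2$. Write the base ideal as $\mathfrak b_0\mathfrak b_1$, where $\mathfrak b_0$ is supported at the isolated points and $\mathfrak b_1$ away from them. On a resolution of the base ideal they define disjoint divisors $E_0$ and $E_1$, and $L-E_0-E_1$ is free.

The divisor $P=L-E_1$ is numerically trivial on $E_0$, and it is the sum of $E_0$ and a free divisor. Hence $P$ is nef. If $e(\mathfrak b_0)$ denotes the Samuel multiplicity, then
$$P^k=(L-E_0-E_1)^k+e(\mathfrak b_0)\ge\mu .$$
Also $P\cdot H^{k-1}\le L\cdot H^{k-1}$. We conclude by the Hodge inequality $P^k(H^k)^{k-1}\le(P\cdot H^{k-1})^k$ for nef divisors ([L], Section 1.6). $\square$

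## 3. The structure of a general projection

Our aim in this section is Proposition 3.4. It says that the part of $X$ lying over a hypersurface of small degree carries little cohomology.

**Notation 3.1.** Let $X\subset\mathbf P^N$ be reduced, of pure dimension $n\ge1$ and degree $d$, with $N=n+1+r$. Choose general homogeneous coordinates $(x_0:y_1:\dots:y_n:t:z_1:\dots:z_r)$. Let $\pi:X\to\mathbf P^{n+1}$ be the projection to $(x_0:y:t)$. It is finite and birational onto a reduced hypersurface $Y$ of degree $d$. The linear space $x_0=y=0$ does not meet $X$.

In the chart $x_0=1$ we write $w=(y,t)$. We denote by $m(w)$ the intersection multiplicity at $w$ of $Y$ with the line through $w$ parallel to the $t$-axis. For $1\le m\le d$ we put
$$X_m=\{x\in X\cap\mathbf C^N:\ m(\pi(x))=m\}.$$

Part 1) of the next lemma is a variant of a result of Mather [Ma]. The use of vanishing theorems in part 2) goes back to Esnault and Viehweg [EV].

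**Lemma 3.2.**

1) *Every fiber of $\pi$ over $\mathbf C^{n+1}$ has at most $n+1$ points.*
2) *If $n+2\le m\le d$, there are two nonzero polynomials of degree at most $(n+1)d/m$ which vanish on $\{w: m(w)\ge m\}$ and whose common zero set has dimension at most $n-1$.*

*Proof.* First we prove 1). Partition $X\cap\mathbf C^N$ into smooth strata. Assume that a general affine map $A:\mathbf C^N\to\mathbf C^{n+1}$ identifies $k$ distinct points $p_i$, lying on strata $S_i$. Apply generic smoothness to the variety of tuples $(A,p_1,\dots,p_k)$. We obtain a tuple such that, for every affine map $\dot A$, there are vectors $v_i\in T_{p_i}S_i$ and $u\in\mathbf C^{n+1}$ with
$$\dot A(p_i)+dA(v_i)=u\quad\text{for all } i .$$

Choose a linear form $\phi_i\neq0$ vanishing on $dA(T_{p_i}S_i)$. Then $\phi_i(\dot A(p_i))=\phi_i(u)$. Suppose that $\sum_{i\in I}c_i\phi_i=0$ is a minimal linear relation, so that $|I|\ge2$. Taking $\dot A$ to be a linear function $\lambda$ times an arbitrary constant vector, we get $\sum_{i\in I}c_i\lambda(p_i)\phi_i=0$. By minimality, $\lambda(p_i)$ does not depend on $i\in I$. This holds for every $\lambda$, which is absurd. So the $\phi_i$ are independent and $k\le n+1$.

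Now we prove 2). Put $c=(n+1)/m<1$ and let $\mathcal J$ be the multiplier ideal of $cY$ on $\mathbf P^{n+1}$. Its zero set $\Sigma$ consists of the points where $|P|^{-2c}$ is not locally integrable, $P$ being a local equation of $Y$. Since $Y$ is reduced, $\Sigma$ has codimension at least $2$.

We claim that the lines meeting $Y$ with multiplicity at least $m$ at a point outside $\Sigma$ do not sweep out a dense set. Otherwise, in a suitable affine chart, there is an $n$-dimensional family of them giving a generically finite map
$$\Phi(u,\sigma)=w(u)+\sigma v(u),$$
with $w(u)\notin\Sigma$ and $P\circ\Phi$ divisible by $\sigma^m$. The Jacobian of $\Phi$ is a nonzero polynomial of degree at most $n$ in $\sigma$. Hence, near a general point of $\sigma=0$, the function $|P\circ\Phi|^{-2c}|\operatorname{Jac}\Phi|^2$ is bounded below by a positive multiple of $|\sigma|^{2n-2cm}=|\sigma|^{-2}$. This is not integrable, which contradicts $w(u)\notin\Sigma$.

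The lines parallel to the $t$-axis are the lines through a general point of $\mathbf P^{n+1}$. Thus $\{m(w)\ge m\}\subset\Sigma$. By Nadel vanishing ([L], Section 9.4), $H^i(\mathcal J(e))=0$ for $i>0$ and $e+n+2>cd$. So $\mathcal J$ is $\lfloor cd\rfloor$-regular and $\mathcal J(\lfloor cd\rfloor)$ is globally generated. Two general sections of this sheaf have the required properties. $\square$

**Lemma 3.3.** *Each $X_m$ has a filtration by closed subsets with at most $n+1$ successive differences. Each of these is a difference of two closed subsets of $\mathbf C^{n+1}\times\mathbf C^r$, defined by polynomials of degree $O(d)$ in $w$ and at most $n+1$ in $z$.*

*Proof.* The map $y:X\cap\mathbf C^N\to\mathbf C^n$ is finite of degree $d$. For $\lambda\in\mathbf C^r$, the characteristic polynomial of the function $t+\lambda\cdot z$ is
$$P(y,t,\lambda)=\prod_{p\mapsto y}\bigl(t-t(p)-\lambda\cdot z(p)\bigr)^{m_p},$$
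where $m_p\ge1$ is the local degree at $p$. On $X$ the coordinates $t$ and $z$ grow at most linearly in $y$. So $P$ is a polynomial of degree at most $d$ in $w=(y,t)$. Moreover $P(w,0)$ is the equation of $Y$.

Let $m(w)=m$. The homogeneous part of degree $m$ in $(\tau,\lambda)$ of $P(y,t+\tau,\lambda)$ is
$$c(w)\prod_{p\in\pi^{-1}(w)}(\tau-\lambda\cdot z(p))^{m_p},\qquad c(w)=\tfrac1{m!}\partial_t^mP(w,0)\ne0 .$$
Its coefficients are polynomials of degree at most $d$ in $w$. By Newton's identities, for every multi-index $\gamma$ with $|\gamma|\le2n+2$ there is a polynomial $\mu_\gamma(w)$ of degree $O(d)$ such that
$$\mu_\gamma(w)=c(w)^{2n+2}\sum_{p\in\pi^{-1}(w)}m_p\,z(p)^\gamma\qquad\text{whenever } m(w)=m .$$

Let $v(z)$ be the column of all monomials of degree at most $n+1$ in $z$. Let $Q(w)=(\mu_{\gamma+\gamma'}(w))$, with $|\gamma|,|\gamma'|\le n+1$, be the associated Hermite matrix. When $m(w)=m$ we have
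$$Q(w)=c(w)^{2n+2}\sum_{p\in\pi^{-1}(w)} m_p\,v(z(p))\,v(z(p))^{\mathsf T}.$$
The vectors $v(z)$ attached to at most $n+2$ distinct points are independent. By Lemma 3.2 (1), the rank of $Q(w)$ is therefore the number $k\le n+1$ of points of $\pi^{-1}(w)$. Also, $(w,z)\in X$ if and only if $v(z)$ lies in the column space of $Q(w)$.

We filter $X_m$ by the rank of $Q$. The piece of rank $k$ is
$$\{\partial_t^jP(w,0)=0\text{ for } j<m,\ \operatorname{rank}(Q(w)\,|\,v(z))\le k\}\ \setminus\ \{c(w)=0\text{ or }\operatorname{rank}Q(w)<k\},$$
which has the required form. $\square$

**Proposition 3.4.** *Let $X$ be as in Notation 3.1.*

1) *We have $b(X)=O(d^{n+1})$ and $\sum_{i>n}h^i(X)=O(d^n)$.*
2) *Let $G\subset\mathbf P^{n+1}$ be a hypersurface of degree at most $e\le d$, which contains $\{x_0=0\}$ and contains no component of $Y$. Then*
$$b(\pi^{-1}G)=O\bigl(d^{n+1}\sqrt{e/d}\,\bigr).$$

*Proof.* We argue by induction on $n$, starting from the trivial case of $d$ points. Thus a general hyperplane section of $X$, such as $X\cap\{x_0=0\}$, has total Betti number $O(d^n)$. By Lemma 2.2 this gives the second assertion of 1).

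We apply Lemma 2.5, with $\ell=d$, to the pieces given by Lemma 3.3. For $m\le n+1$ we take $T=\mathbf C^{n+1}$. For $m\ge n+2$ we take for $T$ the zero set in Lemma 3.2 (2). In both cases we obtain $b(X_m)=O(d^{n+1}/m^2)$. Summing over $m$ proves 1).

Adding the equation of $G$, we get in the same way $b(X_m\cap\pi^{-1}G)=O(d^{n+1}/m^2)$. Taking instead $T=Y\cap G\cap\mathbf C^{n+1}$, we get $b(X_m\cap\pi^{-1}G)=O(ed^n)$. We use the second estimate for $m\le\sqrt{d/e}$ and the first for larger $m$. This proves 2). $\square$

## 4. The Halphen bound

In this section $X\subset\mathbf P^{n+a}$ is irreducible, and we prove part 2) of Theorem 1. We first show that either $X$ lies on an $(n+1)$-fold of bounded degree, or it is generically cut out by equations of small degree. Then we treat each case.

We will use Chardin's bound [Ch]: a reduced projective set of pure dimension $k$ and degree $D$ imposes at most $D\binom{e+k}{k}$ conditions on forms of degree $e$. In particular, such a set in $\mathbf P^{k+2}$ lies on a hypersurface of degree $O(\sqrt D)$. Interpolation in codimension two, as in the next proof, also appears in [BS].

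**Lemma 4.1.** *Let $\sigma_0\ge1$ and let $d$ be large. Then one of the following holds.*

a) *$X$ lies on an irreducible $(n+1)$-fold of degree at most $\sigma_0^{a-1}$.*

b) *There are $a$ polynomials of degree $O(d/\sigma_0)$ which vanish on $X$ and have independent differentials at a general point of $X$.*

*Proof.* We use the coordinates of Notation 3.1, where now $r=a-1$. Let $X_i'\subset\mathbf C^{n+2}$ be the image of $X\cap\mathbf C^N$ under $(w,z_i)$. It has degree $d$. Let $F_i$ be a nonzero polynomial of least degree $\sigma_i$ vanishing on $X'_i$. Then $F_i$ is irreducible and $\sigma_i=O(\sqrt d)$.

Since $\sigma_i<d=\deg Y$, the polynomial $F_i$ involves $z_i$. By minimality, $\partial F_i/\partial z_i$ does not vanish identically on $X_i'$. So $F_1,\dots,F_{a-1}$ have independent differentials at a general point of $X$. If all $\sigma_i\le\sigma_0$, the component of their zero set through that point satisfies a).

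Assume then that $\sigma=\sigma_i>\sigma_0$ for some $i$, and put $Z'=\{F_i=0\}\subset\mathbf C^{n+2}$. For $e\ge2\sigma$, the polynomials of degree at most $e$ modulo $F_i$ form a space of dimension at least $\sigma(e/2)^{n+1}/(n+1)!$. The variety $X'_i$ imposes at most $d(e+1)^n$ conditions on it. Since $\sigma=O(d/\sigma)$, there is a polynomial $F$ of degree $O(d/\sigma)$ vanishing on $X_i'$ but not on $Z'$.

The hypersurface $Z'$ is smooth at a general point of $X_i'$. By Bézout's theorem, $F|_{Z'}$ vanishes along $X'_i$ to order $O(1)$. The vector fields
$$\frac{\partial F_i}{\partial z_i}\frac{\partial}{\partial w_j}-\frac{\partial F_i}{\partial w_j}\frac{\partial}{\partial z_i}$$
span the tangent space of $Z'$ at a general point of $X_i'$, so one of them is transversal to $X_i'$. Applying it to $F$ a bounded number of times, we obtain a polynomial of degree $O(d/\sigma)$ whose restriction to $Z'$ vanishes along $X_i'$ to order exactly one. Together with $F_1,\dots,F_{a-1}$ it satisfies b). $\square$

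**Proposition 4.2.** *Assume that $f_1,\dots,f_a$ have degree at most $\delta$, vanish on $X$ and have independent differentials at a general point of $X$. Then*
$$b(X)=O\bigl(d^{n+1}(\delta/d)^{1/4}\bigr).$$

*Proof.* By Proposition 3.4 (1) we may assume that $\delta/d$ is smaller than a suitable constant. Let $h$ be a maximal minor of the Jacobian matrix of the $f_i$ which does not vanish identically on $X$. The set $X\cap\{h=0\}$ is empty or of pure dimension $n-1$, and has degree at most $ad\delta$. So its image by $\pi$, together with $\{x_0=0\}$, lies on a hypersurface $G=\{g=0\}$ of degree at most $e$, where $\delta\le e=O(\sqrt{d\delta})$. Since $e<d$, $G$ does not contain $Y$.

The open set $U=X\setminus\pi^{-1}G$ is smooth, and its conormal bundle is generated by the $df_i$. We embed $U$ in $\mathbf C^{N+1}$ by $x\mapsto(x,1/g(x))$ and apply Lemma 2.4. After clearing denominators, the points counted by $\alpha_j$ are isolated zeros on $X$ of polynomials of degree $O(e)$. Hence $b(U)=O(de^n)$. The result now follows from Proposition 3.4 (2). $\square$

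The next proposition is where the sharp constant appears. In it $X$ need not be a Cartier divisor on $Z$, and it need not move. To smooth it we differentiate its equation, following Ein, Lazarsfeld and Nakamaye [ELN].

**Proposition 4.3.** *Let $s\ge1$ and $\varepsilon>0$. Assume that $X$ lies on an irreducible $(n+1)$-fold $Z$ of degree $s$, and that $d$ is large in terms of $n,a,s,\varepsilon$. Then $b(X)\le(1+\varepsilon)d^{n+1}/s^n$.*

*Proof.* Fix an integer $M\ge2n+4$, and let $d$ be large with respect to $M$ and $s$. We divide the proof into four steps.

*Step 1. An affine open subset of $Z$.* Choose the coordinates of Notation 3.1 general also with respect to $Z$. Then $Z\to\mathbf P^{n+1}$ is finite of degree $s$. It is étale outside the zero set of a form $\Delta$ of degree $s(s-1)$. Namely, $\Delta$ is the discriminant with respect to $z_1$ of the equation of the image of $Z$ in $\mathbf P^{n+2}$, and $\Delta=1$ if $s=1$.

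Let $g_M$ be the homogenization of one of the polynomials in Lemma 3.2 (2), for $m=M$. Put $g=x_0\,\Delta\, g_M$. Its degree $e$ satisfies
$$e\le(n+1)d/M+s^2<d .$$
The variety $Z^\circ=Z\setminus\{g=0\}$ is affine and étale over $\mathbf P^{n+1}$, hence smooth. The divisor $X^\circ=X\cap Z^\circ$ is nonempty. Its multiplicity at a point $x$ is at most $m(\pi(x))<M$. By Proposition 3.4,
$$b(X)\le\sum_{i\le n}h^i(X^\circ)+O\bigl(d^{n+1}\sqrt{e/d}\,\bigr).\tag{4.3.1}$$

*Step 2. Smoothing $X^\circ$.* Let $\widetilde Z\to Z$ be a resolution which is an isomorphism over $Z^\circ$. Let $H$ be the pullback of the hyperplane class and let $D$ be the strict transform of $X$. Put $A=K_{\widetilde Z}+(n+2)H$. A general curve section of $\widetilde Z$ has genus at most $(s-1)(s-2)/2$, so $A\cdot H^n<s^2$ by adjunction.

The sheaves $\Omega^p_{\mathbf P^N}(p+1)$ are globally generated. Therefore
$$\mathcal O(A)=\Omega^{n+1}_{\widetilde Z}((n+2)H)\quad\text{and}\quad T_{\widetilde Z}(A)=\Omega^n_{\widetilde Z}((n+2)H)$$
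are generated by their global sections on $Z^\circ$. For every line bundle $L$ we have the symbol sequence
$$0\to\mathcal O(A)\to \operatorname{Diff}^{\le1}(L,L(A))\to T_{\widetilde Z}(A)\to0,$$
and $H^1(\mathcal O(A))=0$ by Kawamata–Viehweg vanishing. Hence every $\theta\in H^0(T_{\widetilde Z}(A))$ is the symbol of a differential operator $\nabla_\theta:L\to L(A)$.

If a section of $L$ vanishes to order $k\ge1$ at a point of $Z^\circ$, some $\nabla_\theta$ takes it to a section vanishing there to order $k-1$. Starting from the equation of $D$, we conclude that
$$L=\mathcal O(D+MA)$$
has no base points on $Z^\circ$.

The Jacobian of $\widetilde Z\to\mathbf P^{n+1}$ is a section of $\mathcal O(A)$ without zeros on $Z^\circ$. So $X^\circ$ is the zero set in $Z^\circ$ of a section of $L$. Let $V^\circ$ be the zero set in $Z^\circ$ of a general section $v$ of $L$. It is smooth by Bertini's theorem, and Lemma 2.3 gives
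$$\sum_{i\le n}h^i(X^\circ)\le b(V^\circ).\tag{4.3.2}$$

*Step 3. Counting critical points.* Embed $Z^\circ$ in affine space by the functions $q/g$, where $q$ runs over a basis of the forms of degree $e$. We apply Lemma 2.4 to $V^\circ$, with $\varphi_j=q_j/g$ for general forms $q_j$. By Bertini's theorem,
$$\widetilde Z_j=\widetilde Z\cap\{q_{j+1}=\dots=q_n=0\}$$
is smooth and irreducible of dimension $j+1$, and $H^{j+1}\cdot\widetilde Z_j=se^{n-j}$.

Consider the matrix whose columns are indexed by a basis of $H^0(T_{\widetilde Z}(A))$ and whose rows are
$$\nabla_\theta v,\quad g^2\theta(\varphi_j),\quad\dots,\quad g^2\theta(\varphi_n).$$
Its maximal minors are sections of $L(R)$, where $R=(n-j+2)A+2(n-j+1)eH$. Together with $v\cdot H^0(\mathcal O(R))$ they span a linear system. The base locus of this system on $\widetilde Z_j\cap Z^\circ$ is exactly the finite set counted by $\alpha_j$.

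The $H$-degree of $L(R)$ is at most
$$d'=d+(M+n+2)s^2+2(n+1)es .$$
So Lemma 2.6, applied on $\widetilde Z_j$, gives
$$\alpha_j\le\frac{(d'e^{n-j})^{j+1}}{(se^{n-j})^j}=d'\,(d'/s)^j\,e^{n-j}.$$
Therefore $b(V^\circ)\le d'(d'/s+e)^n$.

*Step 4. Conclusion.* Combining this with (4.3.1) and (4.3.2), we get
$$\frac{b(X)}{d^{n+1}}\le\frac{d'}{d}\Bigl(\frac{d'}{sd}+\frac ed\Bigr)^n+O\bigl(\sqrt{e/d}\,\bigr).$$
Taking first $M$ and then $d$ large, we make $e/d$ arbitrarily small and $d'/d$ arbitrarily close to $1$. $\square$

**Theorem 4.4.** *Let $s\ge1$ and $\varepsilon>0$. Assume that $X$ lies on no irreducible $(n+1)$-fold of degree less than $s$, and that $d$ is large in terms of $n,a,s,\varepsilon$. Then $b(X)\le(1+\varepsilon)d^{n+1}/s^n$.*

*Proof.* Choose $\sigma_0$ so large that, in case b) of Lemma 4.1, Proposition 4.2 gives $b(X)\le d^{n+1}/s^n$. In case a), $X$ lies on an $(n+1)$-fold whose degree is one of the finitely many integers between $s$ and $\sigma_0^{a-1}$. Then Proposition 4.3 applies. $\square$

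If $X$ is nondegenerate, every irreducible $(n+1)$-fold containing it has degree at least $a$. So Theorem 4.4 always applies with $s=a$.

## 5. Divisors on varieties of minimal degree

To prove part 1) of Theorem 1 we have to remove the factor $1+\varepsilon$ when $s=a$. For this we estimate the term of order $d^n$ for divisors on varieties of minimal degree. We end the section with examples.

Most varieties of minimal degree are toric, so we start with a lemma on tori. Volumes of polytopes are normalized so that a basic lattice simplex has volume $1$.

**Lemma 5.1.** *Let $j\ge1$, let $\Delta\subset\mathbf R^j$ be a polytope of diameter $O(d)$, and let $\Delta'$ be the convex hull of its lattice points. For a Laurent polynomial $F$ with exponents in $\Delta$, put $W_F=\{F\ne0\}\subset(\mathbf C^*)^j$. Then*
$$\sum_{i\ne j}h^i(W_F)=O(d^{j-1}),\qquad h^j(W_F)\le\operatorname{Vol}\Delta'+O(d^{j-1}).$$
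*If $F$ is general, then $\chi(W_F)=(-1)^j\operatorname{Vol}\Delta'$.*

*Proof.* The last assertion is Kouchnirenko's formula ([Ko], [Kh]). We have $h^i(W_F)=0$ for $i<j$, since $W_F$ is smooth and affine. For $i>j$ we apply Lemma 2.2, and then Lemma 2.5 to a hyperplane section. This determines $h^j(W_F)$ up to $O(d^{j-1})$ for general $F$. Lemma 2.3 then gives the bound for every $F$. $\square$

**Theorem 5.2.** *Let $X\subset\mathbf P^{n+a}$ be an irreducible nondegenerate variety of dimension $n$ and degree $d$. If $d$ is large in terms of $n$ and $a$, then $b(X)<d^{n+1}/a^n$.*

*Proof.* Let first $n=1$. Then $b(X)\le2+2p_a(X)$. Castelnuovo's bound for the arithmetic genus of an integral curve ([H2]) gives $2p_a(X)\le d^2/a-(a+2)d/a+O(1)$, and we are done.

Let now $n\ge2$ and put $\nu=d/a$, so that $d^{n+1}/a^n=a\nu^{n+1}$. By Theorem 4.4 with $s=a+1$, we may assume that $X$ lies on an $(n+1)$-fold $Z$ of minimal degree $a$. A general hyperplane section of $X$ is irreducible and nondegenerate. So Lemma 2.2 and Theorem 4.4 give
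$$\sum_{i>n}h^i(X)\le(a+o(1))\nu^n.\tag{5.2.1}$$

By the theorem of del Pezzo and Bertini ([EH]), $Z$ is $\mathbf P^{n+1}$, a quadric of rank at least $5$, a rational normal scroll (possibly a cone), or a cone over the Veronese surface. Up to projective equivalence there are finitely many possibilities. In particular
$$\sum_{i\le n}h^i(X)\le\sum_{i\le n+1}h^i(Z\setminus X)+O(1).\tag{5.2.2}$$

*Step 1. Projective space and quadrics of rank at least $5$.* Here the homogeneous coordinate ring of $Z$ is factorial, so $X$ is cut out on $Z$ by a form of degree $\nu$. Deform $X\subset Z$ to a general pair $X'\subset Z'$ of complete intersections of the same type. By Lemma 2.3, the right hand side of (5.2.2) is at most
$$h^{n+1}(Z'\setminus X')+O(1)\le h^n(X')+O(1).$$
The Lefschetz theorem and adjunction give
$$h^n(X')=(-1)^n\chi(X')+O(1)=a\nu^{n+1}-(na+2)\nu^n+O(\nu^{n-1}).$$
Since $na+2>a$, the result follows from (5.2.1).

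*Step 2. A toric model in the remaining cases.* Now $a\ge2$, and $Z$ is the image of
$$\widetilde Z=\mathbf P\bigl(\mathcal O(e_0)\oplus\dots\oplus\mathcal O(e_{n+1-\kappa})\bigr)\longrightarrow\mathbf P^\kappa$$
by the tautological system $|H|$. Either $\kappa=1$, $e_i\ge0$ and $\sum e_i=a$; or $\kappa=2$, $(e_i)=(0,\dots,0,2)$ and $a=4$. Let $\Lambda$ be the pullback of the hyperplane class of $\mathbf P^\kappa$. Then
$$H^{n+1}=a,\qquad H^n\cdot\Lambda=\kappa,\qquad -K_{\widetilde Z}\cdot H^n=na+2 .$$

Let $\Pi$ be the vertex of $Z$, a possibly empty linear space of dimension at most $n-\kappa$. The map $\widetilde Z\to Z$ is an isomorphism outside $E=\Pi\times\mathbf P^\kappa$. The locus $E$ is a divisor precisely when only one $e_i$ is nonzero, and then $E\sim H-e_i\Lambda$.

If $E$ is not a divisor, let $D$ be the strict transform of $X$. If $E$ is a divisor, the class of the strict transform has nonnegative coefficient of $\Lambda$, as one sees by restricting it to $E$. In that case we define $D$ by adding to the strict transform the nonnegative multiple of $E$ which brings this coefficient into $[0,e_i)$.

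Write $D\sim mH+\beta\Lambda$. Then $D\cdot H^n=d$, and $m>0$ for large $d$. Moreover, the class $D/d$ stays in a bounded set. This is clear if $E$ is a divisor. Otherwise it holds because the effective cone is spanned by the torus invariant prime divisors, and these all have positive $H$-degree.

By Lemma 2.5, $b(\Pi\setminus X)=O(d^{n-1})$, since $X$ is cut out by equations of degree $d$. Likewise $b(E\setminus D)=O(d^{n-1})$, since either $\dim E\le n-1$ or $\beta$ is bounded. Hence
$$h^i(Z\setminus X)=h^i(\widetilde Z\setminus D)+O(d^{n-1})\quad\text{for all } i.\tag{5.2.3}$$

*Step 3. The class of $D$.* Let $D_0,\dots,D_{n+2}$ be the invariant prime divisors of $\widetilde Z$, with $D_0\sim\Lambda$. Let $v_i$ be the corresponding primitive vectors. Fix invariant representatives of $H$ and $\Lambda$. Then each real class $\xi$ has a representative $\sum\xi_iD_i$ and a polytope
$$\Delta_\xi=\{u\in\mathbf R^{n+1}:\langle u,v_i\rangle\ge-\xi_i\text{ for all } i\}.$$
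We denote by $\Delta^i_\xi$ the face on which the $i$-th inequality is an equality. Sections of $\mathcal O(D)$ are Laurent polynomials with exponents in $\Delta_D$, and restriction to $D_i$ keeps the exponents in $\Delta_D^i$. We have $\operatorname{Vol}\Delta_H=a$ and $\operatorname{Vol}_n\Delta^i_H=H^n\cdot D_i$.

For $\Delta_\xi\ne\emptyset$, put $\eta_i=-\min_{\Delta_\xi}\langle\cdot,v_i\rangle$, so that $\eta_i\le\xi_i$. Minkowski's first inequality ([S], Section 7.2) gives
$$a^n\operatorname{Vol}\Delta_\xi\le\Bigl(\sum_i\eta_i\,H^n\cdot D_i\Bigr)^{n+1}\le(\xi\cdot H^n)^{n+1}.\tag{5.2.4}$$
If $\operatorname{Vol}\Delta_\xi>0$, the first inequality is an equality only when $\Delta_\xi$ and $\Delta_H$ are homothetic. Note that (5.2.4) implies $\operatorname{Vol}\Delta_D\le a\nu^{n+1}$.

Assume that the theorem fails for a sequence of divisors $X$ on a fixed $Z$, with $d\to\infty$. Passing to a subsequence, $D/d$ converges to a class $\xi$ with $\xi\cdot H^n=1$. We claim that $\xi=H/a$.

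If $E$ is a divisor, this holds because $\beta$ is bounded. Otherwise we apply Lemma 5.1 to each torus orbit. With (5.2.3) this gives
$$b(X)\le\operatorname{Vol}\Delta_D+O(d^n).$$
Thus $\operatorname{Vol}\Delta_\xi\ge a^{-n}$, and equality holds throughout (5.2.4). So $\Delta_\xi$ is a translate of $\Delta_H/a$. Since all $H^n\cdot D_i$ are positive, we also get $\xi_i=\eta_i$ for all $i$. This proves the claim.

It follows that $\Delta_D/\nu$ converges to $\Delta_H$. Also, whenever $H^n\cdot D_i>0$, the convex hull of the lattice points of $\Delta^i_D$ has volume $(H^n\cdot D_i+o(1))\nu^n$.

*Step 4. The term of order $d^n$.* The variety $W=\widetilde Z\setminus(D\cup D_0)$ is the complement of a relatively ample divisor in $\mathbf C^\kappa\times\mathbf P^{n+1-\kappa}$. So it is smooth and affine. Let $D'$ be a general member of $|D|$ and put $W'=\widetilde Z\setminus(D'\cup D_0)$. By Lemma 2.3,
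$$\sum_{i\le n+1}h^i(\widetilde Z\setminus D)\le h^{n+1}(W')+b(D_0\setminus D).$$
Lemma 5.1, applied to the orbits in $D_0$, gives $b(D_0\setminus D)\le(\kappa+o(1))\nu^n$.

We compute $h^{n+1}(W')$ from the Euler characteristic. Let $T$ be the open orbit. For large $d$ the monomials in $\Delta_D$ embed $T$ in projective space, and $T\cap D'$ is a general hyperplane section. By Lemma 2.2, $h^{i-1}(T\cap D')=h^{i+1}(T)$ for $i>n+1$. So $h^i(T\setminus D')=O(1)$ for these $i$.

By Lemma 5.1, the other orbits contribute $O(d^{n-1})$ in degrees $i>n+1$. Also $h^i(W')=0$ for $i\le n$. Summing Euler characteristics over the orbits, we obtain
$$\begin{aligned}
h^{n+1}(W')&=(-1)^{n+1}\chi(W')+O(d^{n-1})\\
&\le\operatorname{Vol}\Delta_D-\Bigl(\sum_{i\ge1}H^n\cdot D_i-o(1)\Bigr)\nu^n\\
&\le a\nu^{n+1}-(na+2-\kappa-o(1))\nu^n .
\end{aligned}$$

Together with (5.2.1), (5.2.2) and (5.2.3), this yields
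$$b(X)\le a\nu^{n+1}-\bigl((n-1)a+2-2\kappa-o(1)\bigr)\nu^n .$$
The number $(n-1)a+2-2\kappa$ is at least $2$, both for $\kappa=1$, $a\ge2$ and for $\kappa=2$, $a=4$. So $b(X)<a\nu^{n+1}$ for large $d$, which contradicts the choice of the sequence. $\square$

This completes the proof of Theorem 1. We now show that its leading constants cannot be lowered.

**Proposition 5.3.** *Let $s\ge a\ge2$, or $s=a=1$. There exist irreducible nondegenerate $n$-folds $X\subset\mathbf P^{n+a}$ of arbitrarily large degree $d$ which lie on no $(n+1)$-fold of degree less than $s$ and satisfy $b(X)\ge(1-o(1))d^{n+1}/s^n$.*

*Proof.* Let $C\subset\mathbf P^a$ be a smooth nondegenerate curve of degree $s$. Let $Z$ be the cone over $C$ with vertex $\mathbf P^{n-1}$. Let $X$ be the section of $Z$ by a general hypersurface of degree $m$, so that $d=sm$. For $m>s$, Bézout's theorem shows that $X$ lies on no $(n+1)$-fold of degree less than $s$.

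The preimage $\widetilde X$ of $X$ in the blow-up of the vertex is smooth, and $\chi(\widetilde X)=(-1)^nsm^{n+1}+O_s(m^n)$ by adjunction. The map $\widetilde X\to X$ contracts $\Gamma\times C$ to $\Gamma$, where $\Gamma\subset\mathbf P^{n-1}$ is a smooth hypersurface of degree $m$. Hence $\chi(X)$ has the same leading term, and $b(X)\ge|\chi(X)|$. $\square$

Our last result shows that singularities can produce a great deal of cohomology when $d$ is not large enough.

**Proposition 5.4.** *For each $n\ge2$ there are constants $c_n>0$ and $d_n$ with the following property. For all $a\ge2$ and $d\ge\max(2a,d_n)$ there is an irreducible nondegenerate $n$-fold $X\subset\mathbf P^{n+a}$ of degree $d$ with $b(X)\ge c_nd^n$. In particular, the inequality of Theorem 5.2 fails for $\max(2a,d_n)\le d\le c_na^n$.*

*Proof.* Put $e=d-a-n+1$. For $x\in\mathbf P^n$, let $f_x=x_0u^n+x_1u^{n-1}+\dots+x_n$. Let $g_x$ be a polynomial of degree $e$ in $u$ whose coefficients are general linear forms in $x$. For each $u\in\mathbf P^1$, the equations $f_x(u)=g_x(u)=0$ define a linear space $B_u\cong\mathbf P^{n-2}$. These spaces sweep out the hypersurface $B$ defined by the resultant of $f_x$ and $g_x$.

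Specialize $g_x$ to $x_0\prod_{i=1}^e(u-u_i)$, with the $u_i$ distinct. Then $B\cap\{x_0=1\}$ becomes a union of $e$ hyperplanes in general position in $\mathbf C^n$, which has $h^{n-1}=\binom en$. By Lemma 2.3, and Lemma 2.5 for the part at infinity,
$$b(B)\ge\binom en-O(e^{n-1}),$$
with a constant depending only on $n$. In particular, for large $e$ the irreducible hypersurface $B$ is not a hyperplane.

Take a rational normal curve $c(u)$ in a space $\mathbf P^{a-1}$ complementary to $\mathbf P^n$ in $\mathbf P^{n+a}$. Let $X$ be the union of the spans of $B_u$ and $c(u)$. It is irreducible and nondegenerate, of dimension $n$ and degree $(n+e)+(a-1)=d$. The complement $X\setminus B$ is a vector bundle over $\mathbf P^1$, so $b(X)\ge b(B)-2$. Since $e\ge d/2-n$, the result follows. $\square$

Proposition 5.4 bounds $d_0(n,a)$ from below, and we have not obtained a matching upper bound. This leaves the following open.

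**Question 5.5.** *For fixed $n\ge2$, can $d_0(n,a)$ be taken of order $a^n$? Does $b(X)\le d^{n+1}$ hold for every irreducible $n$-fold of degree $d\ge2$?*
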